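\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

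\begin{center}
{\LARGE\bf A CR twistor space and rigidity\\[2mm] of solvable connections}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

{\small \hspace{0.1\linewidth}
\begin{minipage}[t]{0.75\linewidth}
{\bf Abstract}\\
Let $M$ be a closed negatively curved manifold which is
3-dimensional, or strictly $1/4$-pinched of higher dimension.
We prove that a connection with solvable holonomy, together with an
arbitrary Higgs field, is determined by its transport along geodesics
among all connections and Higgs fields, unitary or not. In particular,
$M$ has no non-trivial transparent $GL(r,\C)$-pairs, and a sum of
Hermitian line bundles is determined by its Wilson loops. This follows
from a vanishing theorem for divisors on {\bf the CR twistor space}
of $M$. The same theorem shows that a closed 3-manifold of negative
Ricci curvature has no non-trivial conformal Killing tensors.
\end{minipage}
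}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A CR twistor space of a Riemannian manifold}

The method of this paper comes from M.~Verbitsky's work on
$G_2$-manifolds \cite{V} and from its model, LeBrun's twistor space
of a 3-manifold \cite{LeBrun}. One uses the Levi-Civita connection to
put a CR-structure on a bundle of directions, and then treats
connections on the base as CR-holomorphic bundles. We borrow this idea,
but none of the results of \cite{V} (see \cite{FL} for a later study of
the $G_2$ case). We apply it to an inverse problem: is a connection
determined by its holonomy along closed geodesics?

Throughout, $M$ is a closed connected Riemannian manifold of
dimension $n\geq 3$, and all data are smooth. Passing to a double cover,
we may assume that $M$ is oriented. Vector bundles are complex, and
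connections are not assumed to be unitary. The metric
$\langle\cdot,\cdot\rangle$ and other tensors are extended to
$TM\otimes\C$ by complex linearity. The indices $a,b$ run from $3$ to $n$.

Let $F\to M$ be the bundle of oriented orthonormal frames
$(e_1,\dots,e_n)$, and $H_i\in TF$ the horizontal lift of $e_i$. Put
\[
 v:=\frac{e_1+\ii e_2}{\sqrt2},\qquad X:=\frac{H_1+\ii H_2}{\sqrt2}.
\]
A vertical vector on $F$ is determined by its action on the
vector-valued functions $e_i$. We define complex vertical fields $V_a$ by
\begin{equation}\label{eq:V}
 V_av=e_a,\qquad V_a\bar v=0,\qquad V_ae_b=-\delta_{ab}\bar v .
\end{equation}
Then $[\bar V_a,X]=0$, $[\bar V_a,\bar V_b]=0$ and
$[\bar V_a,\bar X]=H_a$.

\begin{definition}
Let $\Tw(M):=F/(SO(2)\times SO(n-2))$. Its fiber over $x\in M$ is the
quadric of null lines $\C v\subset T_xM\otimes\C$. The fields
$X,\bar V_3,\dots,\bar V_n$ project to an involutive sub-bundle
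$B^{0,1}\subset T\Tw(M)\otimes\C$ which meets its conjugate in zero,
that is, to a CR-structure. We call $\Tw(M)$
{\bf the CR twistor space} of $M$.
\end{definition}

\begin{example}
For $n=3$ the vector $e_3$ identifies $\Tw(M)$ with the unit sphere
bundle, and we recover LeBrun's CR-manifold. The higher-dimensional
construction is due to Rossi \cite{Rossi}.
\end{example}

The horizontal part of $B^{0,1}$ has rank one. Hence the pullback of
\emph{any} bundle with connection $(E,\nabla)$ is flat along $B^{0,1}$,
and so is CR-holomorphic: no instanton condition is needed.
We differentiate $E$-valued functions on $F$ with the pullback connection.

\begin{definition}
A smooth $E$-valued function on $F$ is {\bf polynomial} if on the fibers
$F_x$ it is given by polynomials in $e_1,\dots,e_n$ of bounded degree.
It has {\bf weight $m$} if the rotation $v\mapsto \zeta v$, $|\zeta|=1$,
multiplies it by $\zeta^m$. {\bf A CR section} of $E$ is a polynomial
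function $\sigma$ which is a homogeneous polynomial of $v$ alone
and satisfies $X\sigma=0$.
\end{definition}

Thus CR sections of weight $k$ are the CR-holomorphic sections of
$E\otimes\mathcal O(k)$ on $\Tw(M)$. We study their zeros under the
following curvature condition. Let
$R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and
$K(x,y,z,w):=\langle R(x,y)z,w\rangle$, so that $K(e_1,e_2,e_1,e_2)$ is
\emph{minus} the sectional curvature.

\begin{definition}\label{def:neg}
We say that $M$ is {\bf twistor-negative} if the Hermitian matrix
\[
 C_{ab}:=(K+\beta)(v,e_a,\bar v,e_b)
\]
is positive definite at every point of $F$. Here $\beta=0$ if $n\leq4$,
and for $n\geq5$ one may choose any real 4-form $\beta$ on $M$.
\end{definition}

\begin{example}\label{ex:neg}
(i) For $n=3$ we have $C_{33}=-\frac12\Ric(e_3,e_3)$, so the condition
means that the Ricci curvature is negative.

(ii) Let $w=w_1+\ii w_2$, with $w_1,w_2$ orthogonal to $e_1,e_2$ and
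$|w_1|^2+|w_2|^2=1$. By the Bianchi identity,
\[
 K(v,w,\bar v,\bar w)=\frac12\sum_{i,j=1}^2K(e_i,w_j,e_i,w_j)
 -K(e_1,e_2,w_1,w_2).
\]
If the sectional curvatures at a point lie in $[-1,-\delta]$, Berger's
inequality $|K(e_1,e_2,e_3,e_4)|\leq\frac23(1-\delta)$ (\cite{Berger})
bounds this from below by $\delta-\frac13(1-\delta)$. Therefore, all
strictly $1/4$-pinched negatively curved manifolds are
twistor-negative, and pointwise pinching suffices. For $\beta=0$ our
condition is the condition of \cite{Brendle} with the opposite sign.

(iii) Adding a 4-form is Thorpe's trick (see \cite{BM}). For $n\geq5$
it allows us to include every manifold whose curvature operator becomes
negative definite after such a modification. Examples are the complex and
quaternionic hyperbolic manifolds and their small perturbations.
\end{example}

Our main theorem says that the zero set of a CR section never contains
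a smooth family of divisors in the fibers of $\Tw(M)$.

\begin{theorem}\label{thm:main}
Let $M$ be twistor-negative, $L$ a line bundle and $E'$ a vector bundle
on $M$, both with connections. Let $s$ and $s'$ be polynomial functions
with values in $L$ and $E'$. Suppose that $s$ has weight $m>0$, and that
$s\otimes s'$ is a CR section of $L\otimes E'$. Then $s\otimes s'=0$.
\end{theorem}

The proof is given in Section \ref{sec:proof}.

\subsection{Applications to connections and Killing tensors}

\begin{definition}
{\bf A pair} on a vector bundle $E$ consists of a connection $\nabla$ and
an endomorphism $\Phi$, called the Higgs field. It defines a transport along
unit speed geodesics by the equation $\nabla_{\dot\gamma}\xi+\Phi\xi=0$.
The pair is {\bf transparent} if the transport along each closed geodesic
is the identity. Let $\pi:SM\to M$ be the unit sphere bundle and $\theta$
the geodesic vector field. {\bf A geodesic equivalence} between
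$(E,\nabla,\Phi)$ and $(E_0,\nabla_0,\Phi_0)$ is a smooth isomorphism
$W:\pi^*E\to\pi^*E_0$ commuting with the transport:
\begin{equation}\label{eq:transport}
 \nabla_\theta W+\Phi_0W-W\Phi=0 .
\end{equation}
\end{definition}

In negative curvature, Liv\v sic-type theorems convert information about
closed geodesics into a geodesic equivalence. The inverse problem is to
decide whether this equivalence comes from $M$. On surfaces it often does
not: Paternain constructed and classified non-trivial transparent
connections and pairs by means of holomorphic data (\cite{P1}, \cite{P2}).

In higher dimensions, transparent pairs were shown to be trivial when the
connection has no twisted conformal Killing tensors, for instance when it
is unitary with small curvature (\cite{GPSU}, \cite{PS}). Ceki\'c and
Lefeuvre studied the traces of holonomy, or Wilson loops, of unitary
connections. They proved local rigidity at generic connections, and global
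rigidity \emph{within} several classes: flat bundles, sums of line bundles,
bundles of small curvature (\cite{CL1}), and bundles whose rank is small
compared with $n$ (\cite{CL2}).

In the next theorem nothing is assumed about the unknown pair, and there
is no restriction on the rank, on the Higgs fields, or on the size of the
curvature of either connection.

\begin{theorem}\label{thm:pairs}
Let $M$ be a twistor-negative manifold of negative sectional curvature,
for example any negatively curved 3-manifold, or a strictly $1/4$-pinched
negatively curved manifold. Let $W$ be a geodesic equivalence between pairs
$(E,\nabla,\Phi)$ and $(E_0,\nabla_0,\Phi_0)$, and suppose that the holonomy
group of $\nabla_0$ is virtually solvable. Then $W$ is the pullback of an
isomorphism $E\to E_0$ which takes $\nabla$ to $\nabla_0$ and $\Phi$ to
$\Phi_0$.
\end{theorem}

\begin{proof}
It suffices to show that $W$ is constant on the fibers of $SM$. Indeed, the
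odd and even parts of \eqref{eq:transport} then give $\nabla W=0$ and
$\Phi_0W=W\Phi$. This can be checked on a finite cover. We may therefore
assume that the holonomy of $\nabla_0$ lies in a connected solvable algebraic
group. By the Lie--Kolchin theorem, every tensor bundle built from $E_0$
then has a complete flag of parallel sub-bundles.

Suppose that $W$ is not constant on the fibers. Proposition
\ref{prop:factor} gives a non-zero CR section $s\otimes s'$, where $s$ has
positive weight and takes values in such a tensor bundle $\mathcal E$.
Let $\mathcal E_i$ be the smallest member of the flag containing all values
of $s$, and let $s_L\neq0$ be the image of $s$ in
$L=\mathcal E_i/\mathcal E_{i-1}$. By Lemma \ref{lem:finite}, $s'$ is
non-zero on a dense set. Hence $s_L\otimes s'$ is a non-zero CR section,
contrary to Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:loops}
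Let $M$ be as in Theorem \ref{thm:pairs}.
\begin{description}
\item[(i)] Every transparent pair $(\nabla,\Phi)$ on $M\times\C^r$ is
trivial: $\Phi=0$, and $\nabla$ has a global parallel frame.
\item[(ii)] Let $(E_0,\nabla_0)$ be a direct sum of line bundles with unitary
connections, and $(E,\nabla)$ any bundle with a unitary connection. If their
holonomies along every primitive closed geodesic have the same trace, then
they are gauge equivalent.
\end{description}
\end{corollary}

\begin{proof}
The geodesic flow is a transitive Anosov flow. A smooth $GL(r,\C)$-cocycle
over it which is trivial on all closed orbits is a smooth coboundary
(\cite{Kalinin}, \cite{NT}; see \cite{PS}). Two unitary cocycles with equal
traces on all primitive closed orbits are smoothly and unitarily cohomologous
(\cite{CL1}). In both cases we obtain a geodesic equivalence, and Theorem
\ref{thm:pairs} applies.
\end{proof}

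\begin{remark}
The constant $1/4$ in Theorem \ref{thm:pairs} and in Corollary
\ref{cor:loops} (ii) is sharp for $n=4$. On a K\"ahler surface, Clifford
multiplication by a unit vector is a geodesic equivalence between
$\Lambda^{0,1}$ and $\Lambda^{0,0}\oplus\Lambda^{0,2}$. On a compact quotient
of the complex 2-ball, which is non-strictly $1/4$-pinched, the first bundle
has irreducible holonomy, while the second is a sum of line bundles.
Solvability cannot be omitted from Theorem \ref{thm:pairs} either: the
reflection in $y^\bot$, $y\in SM$, is a geodesic equivalence of $TM\otimes\C$
with itself.

For $n=3$, Corollary \ref{cor:loops} (i) settles the problem of transparent
pairs for all negatively curved metrics. For $n\geq4$ we do not settle it
for negatively curved metrics which are not twistor-negative.
\end{remark}

CR sections of the trivial line bundle are the same as trace-free conformal
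Killing tensors. On a surface these are holomorphic tensors, which is the
basis of Kolokoltsov's theorem on polynomial integrals of geodesic flows
(\cite{Kol}). In higher dimensions they vanish when the \emph{sectional}
curvature is negative (\cite{DS}, \cite{HMS}). In dimension three, Bochner's
original hypothesis on the Ricci curvature turns out to be enough in all
degrees.

\begin{corollary}\label{cor:killing}
On a closed 3-manifold of negative Ricci curvature, every trace-free
conformal Killing tensor of positive degree is zero. Every first integral of
the geodesic flow which is polynomial in momenta is a polynomial of the energy.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $s'=1$. A homogeneous polynomial integral
of positive degree restricts to a CR section, so it vanishes on the null cone.
It is therefore divisible by the energy, and the quotient is again an integral.
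\end{proof}

\begin{remark}
Metrics of negative Ricci curvature exist on every closed 3-manifold,
including $S^3$ (\cite{GY}). Corollary \ref{cor:killing} fails in each
dimension $n\geq4$, as a product of two hyperbolic manifolds shows.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polynomial functions on the frame bundle}
\label{sec:poly}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A factor $s$ of a CR section need not satisfy $Xs=0$. In this section we
show that it comes close enough for an integration by parts.

We regard a polynomial function $s$ as a section $x\mapsto s_x:=s|_{F_x}$
of a vector bundle of finite rank on $M$. This bundle has a natural
connection, and $Xs=\nabla_vs$.

\begin{lemma}\label{lem:finite}
Let $\sigma\neq0$ be a CR section. Then there is $N$ such that the $N$-jet of
$x\mapsto\sigma_x$ is non-zero at every point of $M$. The zero set of $\sigma$
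in $F$ has measure zero.
\end{lemma}

\begin{proof}
This is the standard argument for equations of finite type (\cite{Spencer}).
The symbol of $X$ at a covector $\xi$ is multiplication by $\xi(v)$ on
polynomials on the null cone. Since $n\geq3$, the cone is irreducible, so the
symbol is injective for every \emph{complex} $\xi\neq0$. The cokernel of the
transposed symbol is thus a finitely generated graded $\C[\xi]$-module
supported at the origin. By the Nullstellensatz, it vanishes in some degree
$N+1$. This means that, differentiating $X\sigma=0$ $N$ times, we can express
$\nabla^{N+1}\sigma$ linearly through $\sigma,\dots,\nabla^N\sigma$. The
$N$-jet therefore satisfies a linear ODE along every path, and cannot vanish
at a point.

It follows that $\{x:\sigma_x=0\}$ lies in a countable union of smooth
hypersurfaces. On all other fibers, $\sigma$ is a non-zero analytic function.
\end{proof}

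For the rest of this section, $s$ and $s'$ are as in Theorem \ref{thm:main},
and we assume that $\sigma:=s\otimes s'\neq0$. No curvature condition is used.
By Lemma \ref{lem:finite}, the $N$-jets of $s$ and $s'$ vanish nowhere, and
$\Sigma:=\{x\in M: s_x=0\}$ has measure zero.

\begin{lemma}\label{lem:factor}
(i) There is an integer $l$, equal to $0$ unless $n=4$, such that for every
complex vertical vector $Y$
\begin{equation}\label{eq:Ys}
 Ys=\sum_a\langle Yv,e_a\rangle V_as+
 \Bigl(m\langle Yv,\bar v\rangle+\ii l\,\langle Ye_3,e_4\rangle\Bigr)s .
\end{equation}
(Terms containing $l$ are omitted when $n\neq4$.) In particular,
$\bar V_as=0$.

(ii) For each $x\notin\Sigma$ there is a linear form $\alpha_x$ such that
$Xs=\alpha_x(v)s$ on $F_x$.
\end{lemma}

\begin{proof}
(i) Polynomial functions extend to the bundle of complex frames, with fiber
$SO(n,\C)$. The changes of frame which preserve $v$ form a connected group
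$\Gamma\cong SO(n-2,\C)\ltimes\C^{n-2}$, and $\sigma$ is $\Gamma$-invariant.
If $\sigma(u)\neq0$, then $\gamma\mapsto s(u\gamma)/s(u)$ is a regular
function on $\Gamma$ without zeros, equal to $1$ at the identity. By
Rosenlicht's theorem (\cite{Ros}), such a function on a connected algebraic
group is a character. The frames $u$ with $\sigma(u)\neq0$ are dense. For
$n\neq4$ the group $\Gamma$ has no non-trivial characters, so $s$ is
$\Gamma$-invariant.

For $n=4$, $s$ is invariant under $\C^{2}$. Let $s=\sum s_l$ be its Fourier
decomposition under rotations of $e_3,e_4$. We have shown that
$s_l\otimes s_{l'}=0$ for $l\neq l'$. The Taylor series of the $s_l$ at
$x\in M$ lie in the integral domain $\C[SO(4)][[z_1,\dots,z_4]]$, so exactly
one of them is non-zero. Its index is locally constant in $x$, hence constant,
and $s=s_l$.

In all cases $\Gamma$ acts on $s$ by a fixed character. Let $D$ be the vertical
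field with $Dv=v$, $D\bar v=-\bar v$, $De_a=0$; then $Ds=ms$. The vector
$Y-\sum\langle Yv,e_a\rangle V_a-\langle Yv,\bar v\rangle D$ annihilates $v$,
so it is tangent to a $\Gamma$-orbit. This gives \eqref{eq:Ys}.

(ii) Let $u$ be a complex frame over $x$. Trivialize all bundles near $x$, and
take Taylor series at $u$, in coordinates on $M$ and holomorphic coordinates
on $SO(n,\C)$. They lie in a ring of formal power series, which is factorial.
The vector field $X$ acts on this ring as a derivation $\delta$, and
$\delta\sigma=A\sigma$ for some matrix $A$. The series of $\sigma$ is non-zero
by Lemma \ref{lem:finite}.

Let $q$ be a prime factor of $s$. Write $\sigma=q^e\sigma'$, where $e\geq1$
and some component of $\sigma'$ is not divisible by $q$. The equation
$\delta\sigma=A\sigma$ shows that $q^e$ divides $eq^{e-1}(\delta q)\sigma'$,
so $q$ divides $\delta q$. As this holds for each $q$, $s$ divides $Xs$.

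Restricting to the fiber over $x$, we see that the rational function $Xs/s$ is
regular at every $u$. It is $\Gamma$-invariant of weight 1, because $\Gamma$
preserves $X$. Hence it descends to a regular function of degree 1 on the
punctured null cone. This cone is normal, so the function is linear.
\end{proof}

We do not know that $\alpha_x$ stays bounded near $\Sigma$. The following
inequality serves as a substitute. Integrals over $F$ are taken with respect
to the product of the Riemannian and Haar measures.

\begin{lemma}\label{lem:hardy}
Suppose that the connection on $L$ is unitary. There is a constant $c_0$ such
that
\[
 \int_F\rho(|s|^2)\,|Xs|^2\leq\int_F\rho(|s|^2)\,|\bar Xs|^2
 +c_0\sup_\tau\tau\rho(\tau)
\]
for every continuous non-increasing function $\rho>0$ on $[0,\infty)$ for which
$\tau\rho(\tau)$ is non-decreasing.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the maximum norm on a fiber of $F$. Polynomial functions on
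$SO(n)$ have no zero divisors, and we deal with finite-dimensional spaces of
them. Hence $\|\alpha_x\|\,\|s_x\|\leq c_1\|\alpha_xs_x\|$ with a uniform
constant $c_1$, and Lemma \ref{lem:factor} (ii) gives
\begin{equation}\label{eq:cofactor}
 |Xs|\leq c_1\frac{\|(Xs)_x\|}{\|s_x\|}\,|s|
 \qquad\text{on }F_x,\quad x\notin\Sigma .
\end{equation}
Fix $r_0$ smaller than the injectivity radius. For $x\notin\Sigma$, let
$B_x$ be the largest closed ball with center $x$ and radius $r(x)\leq r_0$
on which
\begin{equation}\label{eq:ball}
 \|s_y-s_x\|\leq\tfrac12\|s_x\|,\qquad y\in B_x,
\end{equation}
the fibers being identified by radial parallel transport. We claim that for
each $c_2>0$ there is $r_1\in(0,r_0)$ such that $r(x)<r_1$ implies
\begin{equation}\label{eq:small}
 c_2\Vol(F|_{B_x})\sup_{F|_{B_x}}|Xs|^2\leq\int_{F|_{B_x}}|\bar Xs|^2 .
\end{equation}

Suppose that \eqref{eq:small} fails at points $x_j$ with $r_j=r(x_j)\to0$.
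Choose a frame at $x_j$, trivialize the bundles by radial transport, and
consider $s^{(j)}(z):=s_{\exp_{x_j}(r_jz)}$ on the unit ball of $\R^n$. The
$N$-jet of $s$ is bounded away from zero on $M$. Hence the Taylor polynomial
of $s^{(j)}$ of degree $N$ has norm at least $\mathrm{const}\cdot r_j^N$,
whereas the remainder is $O(r_j^{N+1})$ in $C^1$. After normalization, a
subsequence of $s^{(j)}$ converges in $C^1$ to a non-zero polynomial $P(z,u)$,
$u\in SO(n)$. In the same way, $s'$ gives a non-zero polynomial $P'$. Equality
in \eqref{eq:ball} is attained at some point of $B_{x_j}$, so $P$ is not
constant in $z$.

The operators $r_jX$ converge to $X_0=\langle v,\partial_z\rangle$, so
$X_0(P\otimes P')=0$. Thus $P(z+\lambda v,u)\otimes P'(z+\lambda v,u)$ does not
depend on $\lambda$. Degrees in $\lambda$ add under multiplication, and
therefore $X_0P=0$. On the other hand, $\bar X_0P\neq0$. Otherwise
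$\bar V_aP=0$ would give
$\langle e_a,\partial_z\rangle P=[\bar V_a,\bar X_0]P=0$, and $P$ would be
constant in $z$. So, after rescaling, the left side of \eqref{eq:small} tends
to zero and the right side has a positive limit. This proves the claim.

Let $r(x)<r_1$ and $T:=\frac94\|s_x\|^2$. Over $B_x$ we have $|s|^2\leq T$ and
$\|s_y\|^2\geq T/9$. Using \eqref{eq:cofactor}, \eqref{eq:small} and the two
monotonicity assumptions, we obtain
\begin{align*}
 \int_{F|_{B_x}}\rho(|s|^2)|Xs|^2
 &\leq 9c_1^2\,\rho(T)\Vol(F|_{B_x})\sup_{F|_{B_x}}|Xs|^2\\
 &\leq\frac{9c_1^2}{c_2}\int_{F|_{B_x}}\rho(|s|^2)|\bar Xs|^2 .
\end{align*}
By the Besicovitch covering theorem (\cite[2.8]{Fed}), countably many of these
balls cover $\{x\notin\Sigma: r(x)<r_1\}$ with multiplicity at most $c_3$,
where $c_3$ depends only on $M$ and $r_0$. Take $c_2=9c_1^2c_3$. Then the
integral of $\rho|Xs|^2$ over this set is at most $\int_F\rho|\bar Xs|^2$.

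On the set $\{x\notin\Sigma:r(x)\geq r_1\}$ the norm $\|s_x\|$ is bounded away
from zero, since otherwise \eqref{eq:ball} would force $s$ to vanish over a
ball. Over this set $|Xs|\leq\mathrm{const}\cdot|s|$ by \eqref{eq:cofactor},
which accounts for the last term of the inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polynomial matrices on null lines}
\label{sec:matrices}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Leading coefficients and the Sylvester matrix}

A non-zero tensor of rank one is a product, but its factors are defined only
up to a scalar. For the leading coefficients of an invertible polynomial
matrix, we need a choice of factors which is polynomial in the matrix. The
lemma below provides it. It is a finite-dimensional version of the Pl\"ucker
coordinates on the loop Grassmannian (\cite{PrS}).

Let $E$, $E_0$ be vector spaces of dimension $r$, and let
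$W(\lambda)=\sum_{j\geq0}W_j\lambda^j$ be a polynomial with values in
$\Hom(E,E_0)$ whose determinant is a non-zero constant. Let $d_p$ be the degree
of $\Lambda^pW(\lambda)$, and $\sigma_p$ its leading coefficient. Put
$\mu_p:=d_p-d_{p-1}$ for $1\leq p\leq r$; then $\sum\mu_p=0$. Fix an integer
$k\geq1$ with $k\geq|\mu_p|$ for all $p$, and set
\[
 p_j:=\#\{i:\mu_i\geq j\},\qquad 1-k\leq j\leq k .
\]
Multiplying by $W(\lambda)$ and discarding the powers $\lambda^j$ with
$j\leq-k$, we obtain {\bf the Sylvester matrix}
\[
 S:\;\bigoplus_{j=1-2k}^{0}E\lambda^j\longrightarrow
 \bigoplus_{j=1-k}^{k}E_0\lambda^j .
\]
Its block from $E\lambda^{j'}$ to $E_0\lambda^j$ is $W_{j-j'}$. The $kr$-th
exterior powers of the target and of the source split according to
multidegree. We single out the summands
\begin{align*}
 I&=\bigotimes_{j=1-k}^k\Lambda^{p_j}(E_0\lambda^j), &
 I_0&=\bigotimes_{j=1-k}^0\Lambda^{r}(E_0\lambda^j),\\
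 J&=\bigotimes_{j=1-k}^k\Lambda^{p_j}(E\lambda^{1-k-j}), &
 J_0&=\bigotimes_{j=1-k}^0\Lambda^{r}(E\lambda^j),
\end{align*}
and denote by $\Delta_{IJ}:J\to I$, $\Delta_{IJ_0}:J_0\to I$, etc., the
corresponding blocks of $\Lambda^{kr}S$.

\begin{lemma}\label{lem:sylvester}
We have $\Delta_{I_0J_0}=(\det W)^{\otimes k}$ and
\begin{equation}\label{eq:sylvester}
 \Delta_{IJ_0}\,\Delta_{I_0J_0}^{-1}\,\Delta_{I_0J}
 =\pm\bigotimes_{j=1-k}^k\sigma_{p_j},
\end{equation}
where the sign depends only on $k$ and the $\mu_i$.
\end{lemma}

\begin{proof}
The submatrix of $S$ with $1-k\leq j,j'\leq0$ is block triangular, with $W_0$
on the diagonal. This gives the first formula.

Put $t=\lambda^{-1}$. The Smith normal form over $\C[[t]]$ reads
\[
 W=A(t)\,Q\,B(t),\qquad Q=\diag(\lambda^{\mu_1},\dots,\lambda^{\mu_r}),
 \qquad\mu_1\geq\dots\geq\mu_r,
\]
with $A$ and $B$ invertible over $\C[[t]]$. The exponents are our $\mu_i$, as
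one sees by taking the degrees of exterior powers. Let $\Pi_j$ be the
projection of $\C^r$ onto the first $p_j$ coordinates. Since $\mu_i\geq j$
exactly when $i\leq p_j$,
\begin{equation}\label{eq:lead}
 \sigma_{p_j}=\Lambda^{p_j}\bigl(A(0)\Pi_jB(0)\bigr).
\end{equation}

The source of $S$ is $E[[t]]/t^{2k}E[[t]]$, and its target is
$t^{-k}E_0[[t]]/t^kE_0[[t]]$. Therefore $S=S_AS_QS_B$, where each factor is
induced by multiplication by the corresponding matrix, and $S_A$, $S_B$ are
invertible. Let $f_i$ be the standard basis of $\C^r$. The map $S_Q$ sends the
vectors $f_it^j$, $0\leq j<\mu_i+k$, bijectively to the vectors
$f_i\lambda^j$, $1-k\leq j\leq\mu_i$, and kills the other basis vectors. Hence
$S$ has rank $\sum(\mu_i+k)=kr$. Moreover, the only non-zero block of
$\Lambda^{kr}S_Q$ has multidegrees $(I,J)$, and is equal to
$\pm\bigotimes\Lambda^{p_j}\Pi_j$.

The operators $S_A-A(0)$ and $S_B-B(0)$ strictly lower the degree in $\lambda$.
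So the diagonal blocks of $\Lambda^{kr}S_A$ and $\Lambda^{kr}S_B$ are induced
by $A(0)$ and $B(0)$. Together with \eqref{eq:lead}, this gives
$\Delta_{IJ}=\pm\bigotimes\sigma_{p_j}$. Finally, $\Lambda^{kr}S$ has rank one,
so $\Delta_{IJ}=\Delta_{IJ_0}\Delta_{I_0J_0}^{-1}\Delta_{I_0J}$.
\end{proof}

\subsection{Geodesic equivalences and CR sections}

Negativity of the sectional curvature enters Theorem \ref{thm:pairs} through
the following result of Paternain and Salo. Its unitary case is proved in
\cite{GPSU}.

\begin{claim}[\cite{PS}]\label{claim:PS}
Let $M$ have negative sectional curvature, and let $(\nabla,\Phi)$ be a pair on
$M\times\C^N$. Then each smooth solution $u:SM\to\C^N$ of
$\nabla_\theta u+\Phi u=0$ is a finite sum of fiberwise spherical harmonics.
\qed
\end{claim}

The same then holds for any bundle with a pair, because it is a direct summand
of a trivial bundle with a pair.

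\begin{proposition}\label{prop:factor}
Let $M$ have negative sectional curvature, and let $W:\pi^*E\to\pi^*E_0$ be a
geodesic equivalence which is non-constant on some fiber of $SM$. Then there
are polynomial functions $s$, $s'$, with values in tensor bundles built from
$E_0$ and $E$, such that $s\otimes s'$ is a non-zero CR section. Moreover, $s$
has positive weight and takes values in a bundle of the form
$\bigotimes_j\Lambda^{p_j}E_0\otimes(\det E_0)^{-k}$.
\end{proposition}

\begin{proof}
By Claim \ref{claim:PS}, $W(x,y)$ and $W(x,y)^{-1}$ are polynomial in
$y\in S_xM$. They extend to the complex quadric $\langle y,y\rangle=1$, where
they remain mutually inverse. This quadric contains the null line
$e_3+\lambda v$, for each frame in $F_x$.

Write $\Lambda^pW=\sum_{j\leq d_p}P_{p,j}$, where $P_{p,j}(x,\cdot)$ is a
harmonic homogeneous polynomial of degree $j$, and $P_{p,d_p}$ is not
identically zero on $M$. The coefficient of $\lambda^{d_p}$ in
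$\Lambda^pW(x,e_3+\lambda v)$ is $\sigma_p:=P_{p,d_p}(x,v)$. It is not
identically zero, since a non-zero harmonic polynomial is not divisible by
$\langle y,y\rangle$. The function $\Lambda^pW$ satisfies an equation of the
form \eqref{eq:transport}, which also extends to the complex quadric. We
restrict this equation to $e_3+\lambda v$ and take the coefficient of
$\lambda^{d_p+1}$. The Higgs fields do not contribute, and we get
$X\sigma_p=0$. Thus every $\sigma_p$ is a non-zero CR section.

Let $r$ be the rank of $E$. On each fiber, $\det W\cdot\det W^{-1}=1$.
Comparing the leading terms on the irreducible null cone, we find that
$\det W$ depends only on $x$, so $d_r=0$. By assumption, $d_1>0$. Define
$\mu_p$, $k$ and $p_j$ from the numbers $d_p$ as above. For each frame, form
the Sylvester matrix of $W(x,e_3+\lambda v)$, and put
\[
 s:=\Delta_{IJ_0}\otimes(\det W)^{\otimes(-k)},\qquad s':=\Delta_{I_0J}.
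\]
These are polynomial functions on the whole of $F$, and $s$ takes values in
the required bundle. By Lemma \ref{lem:finite}, all $\sigma_p$ are non-zero on
a dense subset of $F$. On this subset Lemma \ref{lem:sylvester} gives
$s\otimes s'=\pm\bigotimes\sigma_{p_j}$. By continuity this holds everywhere,
so $s\otimes s'$ is a non-zero CR section.

The coefficient $W_{j-j'}$ has weight $j-j'$. Therefore $s$ has weight
\[
 \sum_{j=1-k}^kjp_j-r\sum_{j=1-k}^0j
 =\sum_{i=1}^r\frac{\mu_i(\mu_i+1)}2=\frac12\sum_{i=1}^r\mu_i^2,
\]
which is positive because $\mu_1=d_1>0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing of divisors on the twistor space}
\label{sec:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We shall use the structure equations of the frame bundle in the following form.

\begin{claim}[\cite{KN}]\label{claim:KN}
The vector fields $X$, $V_a$ and their conjugates are divergence-free on $F$,
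and $V_a$, $\bar V_a$ are divergence-free on each fiber. The commutator
$Y=[X,\bar X]$ is vertical, with $Ye_i=-R(v,\bar v)e_i$. On $L$-valued
functions, $X\bar X-\bar XX=Y+\Theta_L(v,\bar v)$, where $\Theta_L$ is the
curvature of $L$. \qed
\end{claim}

The plan is to integrate a Bochner-type formula over the divisor $\{s=0\}$.
This divisor may be singular, so we replace it by a smooth weight concentrated
near it, as in the Poincar\'e--Lelong formula. We integrate by parts twice, in
the horizontal and in the vertical CR directions. Each computation produces
one first order term without a sign, and these two terms cancel. What remains
is positive on the divisor, and has zero average away from it. For $n=3$,
$m=1$ and a nowhere vanishing $s_x$, the limiting identity is the classical
integral formula for the Ricci curvature along a unit vector field
(see \cite{Wal}).

\medskip

{\bf Proof of Theorem \ref{thm:main}. Step 1.}
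Suppose that $s\otimes s'\neq0$. Adding a 1-form to the connection on $L$ and
subtracting it from the connection on $E'$, we may assume that $L$ is unitary.
For $0<\epsilon<\frac12$, put
\[
 G(\tau):=\frac{\log(1+\tau/\epsilon)}{\log(1/\epsilon)},\qquad
 f(\tau):=\frac{G(\tau)}\tau .
\]
Both functions are smooth on $[0,\infty)$, and $G'=f+\tau f'$. Below they are
always evaluated at $|s|^2$. For each complex vector field $Z$,
\begin{equation}\label{eq:Z}
 Z(f\bar s)=G'\,\overline{\bar Zs}+f'\bar s^2\,Zs .
\end{equation}

We start from $\int_F\bigl[X(f\bar s\,\bar Xs)-\bar X(f\bar s\,Xs)\bigr]=0$.
When we expand it by \eqref{eq:Z}, the terms containing $f'\bar s^2$ cancel,
and we get
\[
 \int_FG'\bigl(|\bar Xs|^2-|Xs|^2\bigr)
 =-\int_Ff\bar s\,(X\bar X-\bar XX)s .
\]
Put $\kappa_a:=K(v,\bar v,v,e_a)$. Claim \ref{claim:KN} and \eqref{eq:Ys} give
$(X\bar X-\bar XX)s=-\sum\kappa_aV_as+h_1s$, where
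\[
 h_1=mK(e_1,e_2,e_1,e_2)-\ii l\,K(v,\bar v,e_3,e_4)+\Theta_L(v,\bar v).
\]
Therefore,
\begin{equation}\label{eq:hor}
 \int_FG'\bigl(|\bar Xs|^2-|Xs|^2\bigr)
 =\int_Ff\bar s\sum_a\kappa_aV_as-\int_FGh_1 .
\end{equation}

\medskip

{\bf Step 2.} By \eqref{eq:V}, we have $[V_a,\bar V_b]v=\delta_{ab}v$ and
$[V_a,\bar V_b]e_3=\delta_{a3}e_b-\delta_{b3}e_a$. Since $\bar V_bs=0$, formula
\eqref{eq:Ys} yields
\[
 \bar V_bV_as=-\bigl(m\delta_{ab}
 +\ii l(\delta_{a3}\delta_{b4}-\delta_{b3}\delta_{a4})\bigr)s ,
\]
and \eqref{eq:Z} yields $\bar V_b(f\bar s)=G'\,\overline{V_bs}$. Let $A_{ab}$ be
any smooth matrix function on $F$. Expanding
$\int_F\sum\bar V_b(A_{ab}f\bar s\,V_as)=0$, we obtain
\begin{multline}\label{eq:ver}
 \int_FG'\sum_{a,b}A_{ab}\,V_as\,\overline{V_bs}
 =\int_FG\bigl(m\Tr A+\ii l(A_{34}-A_{43})\bigr)\\
 -\int_Ff\bar s\sum_{a,b}(\bar V_bA_{ab})V_as .
\end{multline}
For $A_{ab}=\delta_{ab}$, this becomes
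\begin{equation}\label{eq:degree}
 \int_FG'\sum_a|V_as|^2=m(n-2)\int_FG .
\end{equation}

\medskip

{\bf Step 3.} Now take for $A$ the matrix $C_{ab}=(K+\beta)(v,e_a,\bar v,e_b)$
of Definition \ref{def:neg}. We have $\bar V_bv=0$, $\bar V_b\bar v=e_b$ and
$\bar V_be_a=-\delta_{ab}v$. By skew-symmetry, only the last argument of
$K+\beta$ contributes to $\bar V_bC_{ab}$, and the 4-form drops out:
\[
 \sum_b\bar V_bC_{ab}=-(n-2)K(v,e_a,\bar v,v)=(n-2)\kappa_a .
\]
We add \eqref{eq:hor}, multiplied by $n-2$, to \eqref{eq:ver}. The terms
containing $\kappa_a$ cancel, and we arrive at
\begin{equation}\label{eq:bochner}
 (n-2)\int_FG'\bigl(|\bar Xs|^2-|Xs|^2\bigr)
 +\int_FG'\sum_{a,b}C_{ab}\,V_as\,\overline{V_bs}=\int_FGh,
\end{equation}
where
\[
 h=m\Tr C+\ii l(C_{34}-C_{43})-(n-2)h_1 .
\]

The function $h$ does not depend on $\epsilon$, and it has zero average on each
fiber of $F$. Indeed, the coefficient of $m$ is
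\[
 \frac12\sum_a\bigl(K(e_1,e_a,e_1,e_a)+K(e_2,e_a,e_2,e_a)\bigr)
 -(n-2)K(e_1,e_2,e_1,e_2),
\]
and all sectional curvatures appearing here have the same average. The term
$\Theta_L(v,\bar v)$ is a multiple of $\Theta_L(e_1,e_2)$, which changes sign
when $e_1$ and $e_3$ are reversed. The terms containing $l$ occur only for
$n=4$, where $\beta=0$. By the Bianchi identity,
$C_{34}-C_{43}=K(v,\bar v,e_3,e_4)$, so these terms are constant multiples of
$K(e_1,e_2,e_3,e_4)$. The average of this function is invariant under cyclic
permutations of $e_1,e_2,e_3$, and hence is zero, again by the Bianchi identity.

\medskip

{\bf Step 4.} The function
\[
 G'(\tau)=\frac1{(\tau+\epsilon)\log(1/\epsilon)}
\]
satisfies the assumptions of Lemma \ref{lem:hardy}, and
$\tau G'(\tau)\leq1/\log(1/\epsilon)$. Since $M$ is compact and
twistor-negative, the eigenvalues of $C$ are bounded from below by some $c>0$.
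We estimate the first term of \eqref{eq:bochner} by Lemma \ref{lem:hardy} and
the second by \eqref{eq:degree}:
\[
 -\frac{(n-2)c_0}{\log(1/\epsilon)}+c\,m(n-2)\int_FG\leq\int_FGh .
\]
As $\epsilon\to0$, the functions $G(|s|^2)$ stay uniformly bounded and converge
to $1$ wherever $s\neq0$. By Lemma \ref{lem:finite}, this happens almost
everywhere. In the limit,
\[
 c\,m(n-2)\Vol(F)\leq\int_Fh=0 .
\]
This is impossible, because $m>0$ and $n\geq3$. \qed

\end{document}
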